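\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\alf}{\mathscr A}
\newcommand{\M}{\mathcal M}
\newcommand{\Bl}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sym}{Sym}

\title[Strictly Ergodic Subshifts of Prescribed Entropy]{Strictly Ergodic Subshifts of Prescribed Entropy\\ over Arbitrary Countable Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every countably infinite group $G$ and every $h\in[0,\log k)$ there is a free, minimal, uniquely ergodic subshift on $k$ letters whose entropy equals $h$ with respect to every sofic approximation of $G$. If $G$ is residually finite, we construct a uniquely ergodic Toeplitz subshift over any given free odometer, with entropy $h$ for every sofic approximation which models that odometer. This adds strict ergodicity to a theorem of F.~Krieger and removes its assumptions on the group. We also show that the invariant measure cannot be prescribed: the Jewett--Krieger theorem fails for non-abelian free groups, which answers a question of Seward.
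\end{abstract}
\maketitle

\section{Introduction}

A subshift is \emph{strictly ergodic} if it is minimal and carries exactly one invariant probability measure. Such a subshift may still be large: Grillenberger \cite{Gr} showed that over $\mathbb Z$ and on $k$ letters its entropy can be any number in $[0,\log k)$. F.~Krieger \cite{Kr} proved that over an infinite residually finite amenable group each of these numbers is the entropy of a Toeplitz subshift. {\L}\k{a}cka and Straszak \cite{LS} deduced his theorem from the continuity of entropy along paths in the Weyl pseudometric. Toeplitz subshifts are minimal, but neither proof controls their invariant measures.

The Krieger theorem has since been extended in two separate directions. Kucharski \cite{Ku} dropped amenability, using sofic entropy with respect to certain approximations of a residually finite group by its finite quotients. Drewlo \cite{Dr} obtained strict ergodicity for $G=\mathbb Z^d$. For amenable groups one also has the Jewett--Krieger theorem \cite{Ro,We2} and, in the residually finite case, the entropy density of uniquely ergodic measures \cite{LM}.

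Less is known about strict ergodicity beyond amenable groups. Residually finite groups have uniquely ergodic Toeplitz subshifts which are measurably isomorphic to odometers \cite{CCG,Go}; these do not have positive entropy. Every countably infinite group has a free minimal action with an invariant measure \cite{El}, see also \cite{We1}. Bernshteyn \cite{Be1} built free subshifts of sofic entropy arbitrarily close to $\log k$, and made them minimal when the group is amenable.

We prove that for \emph{every} countably infinite group and every $h\in[0,\log k)$ there is a free strictly ergodic subshift on $k$ letters whose entropy is $h$ for \emph{all} sofic approximations at once (Theorem~\ref{main}). For a non-sofic group this says only that a free strictly ergodic subshift exists; we are not aware of an earlier proof of that either. For every infinite residually finite group we obtain strictly ergodic Toeplitz subshifts with prescribed entropy and a prescribed free odometer as the maximal equicontinuous factor (Theorem~\ref{toeplitz}). The range of $h$ is optimal.

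One could hope to go further and prescribe the invariant measure up to isomorphism. Seward asked whether measure-preserving actions of free groups always have uniquely ergodic models \cite[Question 5.4]{OQ}. We show that they do not, even if they are ergodic, essentially free and of small entropy (Theorem~\ref{jk}).

Our construction fills holes in stages, as in \cite{JK}. Without F{\o}lner sets we cannot control frequencies by concatenating blocks. Instead we order the coordinates and let the decision to fill a hole depend on the earlier letters. The decisions are made greedily, as in the method of conditional expectations \cite{ES} and in vector balancing games \cite{Sp}. A short computation shows that this controls all invariant measures while using up very few holes. Bounding entropy by ordering the coordinates is a known device, see \cite{Se}. Our use of markers and continuous colourings follows ideas from \cite{GJS,El,Be2}.

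\section{Notation, Basic Definitions and Setting}

We fix a countably infinite group $G$ with identity $e$, and an alphabet $\alf$ with $k\ge2$ letters, two of which are called $0$ and $1$. We put $\alf_*=\alf\cup\{*\}$ and call $*$ a \emph{hole}. The uniform Bernoulli measure on $\alf^G$ is denoted by $\beta$.

A \emph{system} is a non-empty compact metrizable space $X$ on which $G$ acts by homeomorphisms. The set $\M_G(X)$ of its invariant Borel probability measures is weak$^*$ compact and may be empty. For $K\subset G$ we call $X$ \emph{$K$-free} if no element of $K\setminus\{e\}$ has a fixed point, and \emph{free} if it is $G$-free. The measure of a free strictly ergodic system has full support and no atoms, so such a system has no isolated points. A factor map between minimal systems is \emph{almost one-to-one} if some point has exactly one preimage.

A set $M\subset X$ is \emph{$K$-separated} if $gM\cap M=\emptyset$ for $g\in K\setminus\{e\}$. If $M$ is $L^{-1}L$-separated, then the sets $gM$, $g\in L$, are disjoint. If $K$ is finite, every $K$-free zero-dimensional system has a finite partition into $K$-separated clopen sets.

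The shift action is $(gx)(f)=x(fg)$. For a subshift $X$ and a finite $F\subset G$ let $\Bl_F(X)=\{x|_F:x\in X\}$. A map $b$ from a system to a finite set induces the equivariant map $\hat b(z)=(b(gz))_{g\in G}$. A configuration $x\in\alf^G$ \emph{completes} $y\in\alf_*^G$ if $x(g)=y(g)$ whenever $y(g)\ne*$. A configuration $x$ is \emph{Toeplitz} if each $g\in G$ lies in a coset of a finite index subgroup on which $x$ is constant. Its orbit closure is then a \emph{Toeplitz subshift}. An \emph{odometer} is a system $\varprojlim G/H_n$, where $H_1\supset H_2\supset\dots$ have finite index. It is strictly ergodic, and it is free if, for instance, the $H_n$ are normal with trivial intersection.

A map $\sigma\colon G\to\Sym(V)$ is \emph{$L$-faithful at} $v\in V$ if $\sigma(e)v=v$, $\sigma(g)\sigma(f)v=\sigma(gf)v$ for $g,f\in L$, and $g\mapsto\sigma(g)v$ is injective on $L$. A \emph{sofic approximation} is a sequence $\Sigma=\{\sigma_i\colon G\to\Sym(V_i)\}$, with $V_i$ finite, such that for every finite $L$ the proportion of vertices at which $\sigma_i$ is $L$-faithful tends to $1$. For a labelling $a$ of $V_i$ and $v\in V_i$ put $a^v(g)=a(\sigma_i(g)v)$. Given a subshift $X$, let $\Mod_i(X,F,\delta)$ be the set of labellings $a$ such that $a^v|_F\in\Bl_F(X)$ for all but at most $\delta|V_i|$ vertices $v$. The \emph{sofic entropy} of $X$ is
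\[
h_\Sigma(X)=\inf_{F\text{ finite},\ \delta>0}\ \limsup_{i\to\infty}\frac{\log|\Mod_i(X,F,\delta)|}{|V_i|}.
\]
We say that $\Sigma$ \emph{models} a system $Z$ with metric $\rho$ if, along a subsequence, there are maps $\phi_i\colon V_i\to Z$ which are \emph{asymptotically equivariant}, that is,
\[
\frac1{|V_i|}\sum_{v\in V_i}\rho\big(g\phi_i(v),\phi_i(\sigma_i(g)v)\big)\to0\quad\text{for every }g\in G.
\]
We use the following standard facts, see \cite[Chapter 10]{KL} and \cite[Section 2.4]{Be1}.
\begin{enumerate}
\item[(S1)] The above formula computes the sofic topological entropy, a conjugacy invariant defined for all systems. It is non-negative if $\Sigma$ models the system and is $-\infty$ otherwise. For amenable $G$ it is the usual topological entropy.
\item[(S2)] For a system with exactly one invariant measure it equals the sofic entropy of that measure. The latter is an isomorphism invariant, and is at most the Shannon entropy of any finite generating partition.
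\item[(S3)] Every proper subshift of $\alf^G$ has sofic entropy less than $\log k$.
\end{enumerate}

\begin{rem}\label{emp}
Let $\mathcal U$ be an open set of probability measures on the full shift which contains $\M_G(X)$. If $F$ is large, $\delta$ is small and $i$ is large, then for every $a\in\Mod_i(X,F,\delta)$ the empirical distribution of the points $a^v$ lies in $\mathcal U$. Otherwise a limit of counterexamples would be an invariant measure on $X$ outside $\mathcal U$.
\end{rem}

\section{Rules for Filling Holes}

In this section and the next one $Y\subset\alf_*^G$ is a free strictly ergodic subshift with invariant measure $m$. We regard $\Omega=Y\times\alf^G$ as a subshift and write $\omega=(y,x)$ for its points. The key result here is Proposition~\ref{balance}.

\subsection{Rules and Their Measures}
Order $\alf_*$, enumerate $G$ starting with $e$, and let $\prec$ be the resulting lexicographic order on $Y$. The \emph{past} of $y$ is $P(y)=\{g\in G: gy\prec y\}$. As $Y$ is free, the set $\{y:g\in P(y)\}$ is clopen for each $g$. A function on $\Omega$ is \emph{predictable} if it is locally constant and depends only on $y$ and $x|_{P(y)}$. A \emph{rule} is a predictable map $r\colon\Omega\to\alf_*$. It defines the subshift
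\[
X_r=\big\{\omega\in\Omega: r(g\omega)\in\{x(g),*\}\text{ for all }g\in G\big\}.
\]
A rule $r'$ \emph{extends} $r$ if $r'=r$ wherever $r\ne*$. In that case $X_{r'}\subset X_r$.

Given $r$, fix a finite $K\ni e$ such that $r(\omega)$ depends only on $\omega|_K$. By compactness there is an initial segment $N\ni e$ of $G$ such that $(gy)|_N\ne y|_N$ for all $y\in Y$ and $g\in K\setminus\{e\}$. For $u\in\alf_*^G$ let $c(u)$ be the lexicographic rank of $u|_N$. Then
\begin{equation}\label{local}
r(y,x)\text{ depends only on }y|_K\text{ and on the }x(g)\text{ with }g\in K,\ c(gy)<c(y).
\end{equation}
Hence for $(y,\xi)\in\Omega$ the equations
\[
x(g)=\begin{cases} r(gy,gx)&\text{if }r(gy,gx)\ne*,\\ \xi(g)&\text{otherwise}\end{cases}
\]
have a unique solution $x$, found by induction on $c(gy)$. Put $\Phi_r(y,\xi)=(y,x)$. The induction has boundedly many rounds, so $\Phi_r$ is a continuous equivariant retraction of $\Omega$ onto $X_r$. In particular $X_r$ projects onto $Y$. Define
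\[
\mu_r=(\Phi_r)_*(m\times\beta)\in\M_G(X_r),\qquad \theta(r)=\mu_r(r=*).
\]
Let $\mathbf e_a$, $a\in\alf$, be the standard basis of $\mathbb R^\alf$. Let $p_r(\omega)$ be $\mathbf e_{r(\omega)}$ if $r(\omega)\ne*$, and the uniform probability vector otherwise. Put $\zeta_r(\omega)=\mathbf e_{x(e)}-p_r(\omega)$.

\begin{lem}\label{char}
The measure $\mu_r$ is the only $\nu\in\M_G(\Omega)$ such that $\int\psi\zeta_r\,d\nu=0$ for every real predictable $\psi$.
\end{lem}

\begin{proof}
The condition says that the conditional law of $x(e)$ given $y$ and $x|_{P(y)}$ is $p_r$. It holds for $\mu_r$, because in the construction of $\Phi_r$ the letters $x|_{P(y)}$ depend only on $y$ and $\xi|_{P(y)}$.

Suppose that it holds for $\nu$. Since $\nu$ projects to $m$, we may write $\nu=\int\nu_y\,dm(y)$. By invariance, for almost every $y$ and all $g$, the $\nu_y$-conditional law of $x(g)$ given all $x(f)$ with $fy\prec gy$ is $p_r(g\omega)$. Every finite subset of $G$ lies in a finite set $S$ such that $g\in S$, $f\in Kg$ and $c(fy)<c(gy)$ imply $f\in S$. List $S$ in the increasing order of the points $gy$. By \eqref{local} and the chain rule, the law of $x|_S$ under $\nu_y$ is determined by $r$. Thus $\nu=\mu_r$.
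\end{proof}

\subsection{Controlling All Invariant Measures}

\begin{prop}\label{balance}
Let $r$ be a rule, $\mathcal U$ a neighbourhood of $\mu_r$ in $\M_G(\Omega)$, and $\eps>0$. Then $r$ has an extension $r'$ with $\M_G(X_{r'})\subset\mathcal U$ and $\theta(r')>\theta(r)-\eps$.
\end{prop}

\begin{proof}
We may assume that $\nu(r=*)>\theta(r)-\eps/2$ for $\nu\in\mathcal U$. By Lemma~\ref{char} and compactness there are $\delta>0$ and real predictable $\psi_1,\dots,\psi_s$ such that the vector-valued function $\phi=(\psi_1\zeta_r,\dots,\psi_s\zeta_r)$ satisfies
\[
\nu\in\M_G(\Omega),\quad\Big\|\int\phi\,d\nu\Big\|\le\delta\quad\Longrightarrow\quad\nu\in\mathcal U.
\]
The norm is Euclidean, and after rescaling we have $\|\phi\|\le1$. For $a\in\alf$ let $\phi_a=(\psi_j(\mathbf e_a-p_r))_{j\le s}$. These functions are predictable, $\phi=\phi_{x(e)}$, and $\sum_a\phi_a=0$ wherever $r=*$.

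Take $D\subset G$ of large finite cardinality $n$, and put
\[
\Psi(\omega)=\frac1{n^2}\sum_{\substack{(f,g)\in D\times D\\ fg^{-1}\in P(y)}}\phi(fg^{-1}\omega).
\]
The function $\Psi$ is predictable. Indeed, for $g\in P(y)$ the value $\phi(g\omega)$ involves only letters $x(f)$ with $fy\preceq gy\prec y$. Let $\nu\in\M_G(\Omega)$. Apply Jensen's inequality, expand the square, and order each pair of distinct $f,g\in D$ so that $fy\prec gy$. By invariance we get
\begin{equation}\label{key}
\Big\|\int\phi\,d\nu\Big\|^2\le\int\Big\|\frac1n\sum_{g\in D}\phi(g\omega)\Big\|^2d\nu\le\frac1n+2\int\langle\phi,\Psi\rangle\,d\nu.
\end{equation}

Put $\eta=\delta^2/4$. Let $E$ be the set where $r=*$ and $\max_a\langle\phi_a,\Psi\rangle>\eta$. On $E$ let $r'$ be the first letter $a$ which minimizes $\langle\phi_a,\Psi\rangle$. This minimum is at most $-\eta/k$, since the $k$ numbers add up to zero. Off $E$ let $r'=r$. Then $r'$ is a rule extending $r$.

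On $X_{r'}$ we have $\langle\phi,\Psi\rangle\le\eta$ everywhere; note that $\phi=0$ at the points of $X_{r'}$ with $r\ne*$. If $n\ge2/\delta^2$, then \eqref{key} gives $\M_G(X_{r'})\subset\mathcal U$.

Now take $\nu=\mu_{r'}$. Off $E$ we have $\zeta_r=\zeta_{r'}$, and the indicator of $E$ is predictable. So Lemma~\ref{char} for $r'$ shows that $\langle\phi,\Psi\rangle$ has integral zero over the complement of $E$. Thus \eqref{key} yields
\[
0\le\frac1n-\frac{2\eta}k\,\mu_{r'}(E).
\]
For large $n$ we get $\mu_{r'}(E)<\eps/2$. Since $\mu_{r'}\in\mathcal U$, it follows that $\theta(r')=\mu_{r'}(r=*)-\mu_{r'}(E)>\theta(r)-\eps$.
\end{proof}

\subsection{Planting Patterns}

\begin{lem}\label{plant}
Let $r$ be a rule, $0\le t<\theta(r)$, $\eps>0$, and let $F\subset G$ be finite. There are an extension $r'$ of $r$ with $t<\theta(r')<t+\eps$ and non-empty open sets $U_w\subset Y$, $w\in\Bl_F(X_r)$, such that $\omega|_F=w$ for every $\omega=(y,x)\in X_{r'}$ with $y\in U_w$.
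\end{lem}

\begin{proof}
For a clopen $U\subset Y$ and a continuous $b\colon U\to\alf$, let $r[b]$ be the rule equal to $b(y)$ when $r=*$ and $y\in U$, and equal to $r$ otherwise. Then $\Phi_{r[b]}(y,\xi)=\Phi_r(y,\xi^b)$, where $\xi^b(g)=b(gy)$ if $gy\in U$ and $\xi^b(g)=\xi(g)$ otherwise. Choose a finite $L\ni e$ such that $r(\Phi_r(\omega))$ and $\Phi_r(\omega)|_F$ depend only on $\omega|_L$. The number $\theta(r[b])$ is the probability that $y\notin U$ and $r(\Phi_r(y,\xi^b))=*$. So if $b'$ extends $b$ to $U'\supset U$, then $r[b']$ extends $r[b]$ and
\begin{equation}\label{lip}
|\theta(r[b'])-\theta(r[b])|\le|L|\,m(U'\setminus U).
\end{equation}

For each $w$ pick $(y_w,\xi_w)$ with $\Phi_r(y_w,\xi_w)|_F=w$. This is an open condition and non-empty open subsets of $Y$ are uncountable, so we may take the $y_w$ in distinct orbits. Choose clopen sets $U_w\ni y_w$ on which $y|_L$ is constant, so small that all the sets $gU_w$, $g\in L$, are disjoint and have total measure less than $(\theta(r)-t)/|L|$. Let $b$ equal $\xi_w(g)$ on $gU_w$. Then $\theta(r[b])>t$ by \eqref{lip}. A point $(y,x)\in X_{r[b]}$ equals $\Phi_r(y,x^b)$. If $y\in U_w$, then $x^b|_L=\xi_w|_L$, so this point has the pattern $w$ on $F$.

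Finally, extend $b$ by the letter $0$ to all of $Y$ in finitely many steps, each time adding a clopen set of measure less than $\eps/|L|$. The last rule has $\theta=0$. By \eqref{lip} we can take for $r'$ the last rule in this sequence with $\theta>t$.
\end{proof}

\section{Sofic Entropy}

We now show that the density of holes measures the entropy added to $Y$, whatever the sofic approximation.

\begin{lem}\label{entropy}
Let $r$ be a rule and $\Sigma$ a sofic approximation.
\begin{enumerate}
\item One has $h_\Sigma(X_r)\ge h_\Sigma(Y)+\theta(r)\log k$.
\item If $s>0$ and $X\subset X_r$ is a subshift with $\nu(r=*)<s$ for all $\nu\in\M_G(X)$, then $h_\Sigma(X)\le h_\Sigma(Y)+s\log k$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $K,N,c$ be as in \eqref{local}. Write $\sigma=\sigma_i$ and $V=V_i$, and fix $u\in\alf_*^V$. Call $v\in V$ \emph{active} if $\sigma$ is $NK$-faithful at $v$ and $u^v|_{NK}=y|_{NK}$ for some $y\in Y$. For $a\in\alf^V$ put $r_v(a)=r(y,a^v)$ if $v$ is active, and $r_v(a)=*$ otherwise. Let $n(a)$ be the number of vertices with $r_v(a)=*$. If $v$ is active, then $c(u^{\sigma(g)v})=c(gy)$ for $g\in K$. So if we list $V$ with $c(u^v)$ non-decreasing, then $r_v(a)$ depends only on the letters of $a$ at earlier vertices.

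(1) For $\xi\in\alf^V$ define $a_\xi$ along this list: $a_\xi(v)=r_v(a_\xi)$ if this is a letter, and $a_\xi(v)=\xi(v)$ otherwise. If $\xi$ is uniformly distributed, each possible outcome $a$ has probability $k^{-n(a)}$. The Shannon entropy of $a_\xi$ is therefore $\mathbb E\,n(a_\xi)\log k$, and there are at least $k^{\mathbb E\,n(a_\xi)}$ outcomes.

Fix a finite $F\supset K$ and $\delta,\eps>0$. The number of rounds in the recursion is bounded independently of $i$ and $u$. Hence there is a finite $L\supset NK$ with the following property: if $\sigma$ is $L$-faithful at $v$ and $u^v|_L=y|_L$ with $y\in Y$, then
\[
(u^v,a_\xi^v)|_F=\Phi_r(y,\xi^v)|_F\quad\text{for all }\xi,
\]
and the right hand side involves only $(y,\xi^v)|_L$. For such $v$ the pattern $\xi^v|_L$ is uniformly distributed. So $r_v(a_\xi)=*$ with probability $q(y)=\beta\{\xi':r(\Phi_r(y,\xi'))=*\}$. The function $q$ depends only on $y|_L$, and $\int q\,dm=\theta(r)$.

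By Remark~\ref{emp} for $Y$, there are $F'$ and $\delta'$ such that for all large $i$ and all $u\in\Mod_i(Y,F',\delta')$ we have $\mathbb E\,n(a_\xi)\ge(\theta(r)-\eps)|V|$, and all pairs $(u,a_\xi)$ lie in $\Mod_i(X_r,F,\delta)$. Consequently
\[
|\Mod_i(X_r,F,\delta)|\ge|\Mod_i(Y,F',\delta')|\cdot k^{(\theta(r)-\eps)|V|},
\]
which proves (1).

(2) Let $F\supset NK$ and $i$ be large, let $\delta$ be small, and take $(u,a)\in\Mod_i(X,F,\delta)$. Then $u\in\Mod_i(Y,F,\delta)$. Outside a set of at most $2\delta|V|$ vertices, $v$ is active and $r_v(a)\in\{a(v),*\}$. By Remark~\ref{emp} for $X$ we also have $n(a)\le s|V|$. Given $u$, we can reconstruct $a$ along the list from the exceptional set, the letters on it, and the word formed by the letters at the vertices with $r_v(a)=*$. This word can be padded to length $\lfloor s|V|\rfloor$. Hence
\[
|\Mod_i(X,F,\delta)|\le|\Mod_i(Y,F,\delta)|\cdot k^{(s+2\delta)|V|}\sum_{j\le2\delta|V|}\binom{|V|}j.
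\]
Let $i\to\infty$, and then let $F$ increase to $G$ and $\delta\to0$.
\end{proof}

\begin{thm}\label{ext}
Let $0\le t<m(y(e)=*)$. There is a strictly ergodic subshift $X\subset\Omega$ such that $x$ completes $y$ for all $(y,x)\in X$, the projection $X\to Y$ is almost one-to-one, and $h_\Sigma(X)=h_\Sigma(Y)+t\log k$ for every sofic approximation $\Sigma$.
\end{thm}

\begin{proof}
Let $F_1\subset F_2\subset\dots$ be finite sets which exhaust $G$. Start with the rule $r_0(y,x)=y(e)$, for which $\theta(r_0)>t$. Given $r_{n-1}$ with $\theta(r_{n-1})>t$, apply Lemma~\ref{plant} with $F=F_n$ and $\eps=1/n$. This gives a rule $r_n'$ and open sets $U^n_w$. By Proposition~\ref{balance}, $r_n'$ has an extension $r_n$ with $\theta(r_n)>t$ such that $\M_G(X_{r_n})$ has diameter less than $1/n$, in a fixed metric on $\M_G(\Omega)$, and
\begin{equation}\label{upper}
\nu(r_n'=*)<t+1/n\quad\text{for all }\nu\in\M_G(X_{r_n}).
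\end{equation}
Put $X=\bigcap_nX_{r_n}$. It projects onto $Y$, and $\M_G(X)=\bigcap_n\M_G(X_{r_n})$ consists of exactly one measure.

Let $\omega,\omega'\in X$ and $w=\omega|_{F_n}$. As $Y$ is minimal, some $g\omega'$ lies over $U^n_w$, and then it agrees with $\omega$ on $F_n$. So $X$ is minimal.

The open set $O_n=\bigcup_wU^n_w$ meets every non-empty cylinder of $Y$ with shape $F_n$. By the Baire theorem some $y$ lies in infinitely many $O_n$. All points of $X$ over $y$ agree on infinitely many $F_n$, so there is only one such point.

Lemma~\ref{entropy}(2), applied to $r_n'$, and \eqref{upper} give $h_\Sigma(X)\le h_\Sigma(Y)+t\log k$. For each $F$ we have $\Bl_F(X)=\Bl_F(X_{r_n})$ for large $n$, so $h_\Sigma(X)=\inf_nh_\Sigma(X_{r_n})$. Lemma~\ref{entropy}(1) gives the opposite inequality.
\end{proof}

\section{Thin Systems}

To apply Theorem~\ref{ext} we need a subshift $Y$ which consists mostly of holes and can be read off from its completions. We obtain it from a system that plays the role of an odometer, and then construct such a system for every group.

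The \emph{$B$-name} of a point $z$ is $(\mathbf 1_B(gz))_{g\in G}$. A set $B$ \emph{determines} a set $A$ if any two points with the same $B$-name have the same $A$-name. Translates of $B$ determine the same sets as $B$. We call a free, strictly ergodic, zero-dimensional system \emph{thin} if, for any finitely many clopen sets, every non-empty clopen set has a non-empty clopen subset which determines all of them. Every free odometer is thin, because one cylinder of level $n$ determines all cylinders of levels up to $n$.

\subsection{Symbolic Coding}

\begin{prop}\label{frame}
Let $Z$ be thin and $0\le t<1$. There are a free strictly ergodic subshift $Y\subset\{0,1,*\}^G$ and a factor map $Y\to Z$, injective over the complement of one orbit and at most two-to-one, such that:
\begin{enumerate}
\item the invariant measure of $\{y:y(e)=*\}$ is greater than $t$;
\item no $x\in\alf^G$ completes two different points of $Y$;
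\item $h_\Sigma(Y)=0$ if $\Sigma$ models $Z$, and $h_\Sigma(Y)=-\infty$ otherwise.
\end{enumerate}
\end{prop}

\begin{proof}
Let $m$ be the invariant measure of $Z$ and $\eps=(1-t)/3$. Choose a non-empty clopen $Q$ with $m(Q)<\eps$. By minimality there is a finite $T_0$, with $|T_0|\ge2$, such that $T_0z$ meets $Q$ for every $z$. Let $T=T_0\cup\{\tau\}$, where $\tau\notin T_0T_0^{-1}T_0$. Then $Tg=T$ only for $g=e$. Indeed, otherwise $\tau\in T_0g$, and another element of $T_0$ is moved by $g$ into $T_0$, so that $g\in T_0^{-1}T_0$. This contradicts the choice of $\tau$. Put $L=TT^{-1}T\supset T$.

Choose a non-empty clopen $C$, disjoint from $Q$, with $m(C)<\min(\eps,1/|L|)$. Then $L^{-1}C\ne Z$. So there is a non-empty clopen $L^{-1}L$-separated set $C_0$ with $LC_0\cap C=\emptyset$ and $m(LC_0)<\eps$. Fix $z_0\in C$ and disjoint non-empty clopen sets $C_1,C_2,\ldots\subset C\setminus\{z_0\}$ which converge to $z_0$. Enumerate the clopen subsets of $Z$ as $A_0,A_1,\dots$. For $n\ge0$ choose a non-empty clopen $B_n\subset C_n$ which determines $C_{n+1}$ and $A_n$. Define
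\[
b=\begin{cases}
0&\text{on }TB_0\text{ and on }C\setminus\bigcup_{n\ge1}B_n,\\
1&\text{on }(LB_0\cup Q)\setminus TB_0\text{ and on }\bigcup_{n\ge1}B_n,\\
*&\text{elsewhere.}
\end{cases}
\]
Then $m(b=*)>t$, and $b$ is continuous away from $z_0$.

Let $\tilde Y$ be the closure of $\{(z,\hat b(z)):z\notin Gz_0\}$. For $(z,y)\in\tilde Y$ we have $y(g)=b(gz)$ if $gz\ne z_0$, and $y(g)\in\{0,1\}$ if $gz=z_0$. Thus $\tilde Y\to Z$ is onto, at most two-to-one, and injective over $Z\setminus Gz_0$. Every subsystem of $\tilde Y$ projects onto $Z$, so it contains all points over $Z\setminus Gz_0$. Hence $\tilde Y$ is minimal. It is free, and since $m(Gz_0)=0$ it has exactly one invariant measure, which is isomorphic to $m$.

Let $(z,y)\in\tilde Y$ and let $x$ complete $y$. We claim that
\[
z\in B_0\iff x|_T\equiv0.
\]
The implication from left to right is clear. Suppose that $x|_T\equiv0$. Some point of $Tz$ lies in $Q$, and then it must lie in $TB_0$. So $z=gz'$ with $g\in T^{-1}T$ and $z'\in B_0$. For each $f\in T$ we have $fgz'\in LB_0$ and $x(f)=0$, whence $fgz'\in TB_0$. The translates of $B_0$ by elements of $L$ are disjoint, so $fg\in T$. Thus $Tg=T$ and $g=e$, which proves the claim.

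Applying the claim along the orbit, we recover the $B_0$-name of $z$ from $x$. The $B_n$-name gives the $C_{n+1}$-name, and $gz\in B_{n+1}$ if and only if $gz\in C_{n+1}$ and $x(g)=1$. By induction $x$ gives all $B_n$-names, so it gives $z$. It also gives $y$, since $y(g)=x(g)$ when $gz=z_0$. Therefore $\tilde Y$ is conjugate to its projection $Y\subset\{0,1,*\}^G$, and (1) and (2) hold.

By (S2) we have $h_\Sigma(Z)=h_\Sigma(Y)$, and this number is at most the Shannon entropy of the law of $y(e)$. Repeating the construction with $t$ close to $1$ shows that $h_\Sigma(Z)\le0$. Now (3) follows from (S1).
\end{proof}

\subsection{Colourings}
For a finite symmetric $K\ni e$ let
\[
\Col(K)=\big\{c\in\{1,\dots,|K|\}^G: c(fg)\ne c(g)\text{ for all }f\in K\setminus\{e\},\ g\in G\big\}.
\]
This subshift is $K$-free. Each element of $G$ has $|K|-1$ neighbours, so every proper partial colouring of $G$ extends greedily to a point of $\Col(K)$. In particular, any finitely many patterns of $\Col(K)$ occur together in one of its points.

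\begin{lem}\label{greedy}
Let $W$ be a $K$-free zero-dimensional system. Every continuous map from a clopen subset of $W$ to $\{1,\dots,|K|\}$ with $K$-separated level sets extends to such a map on $W$. Moreover, there is a $K$-separated clopen set $M$ with $KM=W$.
\end{lem}

\begin{proof}
Partition the uncoloured part into finitely many $K$-separated clopen sets and treat them one after another. Give each point $w$ the least colour not yet used in $Kw$. If we start from the empty map, we can take for $M$ the set of points of colour $1$.
\end{proof}

The action on $(\alf^G,\beta)$ is essentially free, and a Borel graph of maximal degree $d$ has a Borel colouring with $d+1$ colours \cite[Proposition 4.6]{KST}. So there is a Borel map $\chi_K\colon\alf^G\to\{1,\dots,|K|\}$ with $\hat\chi_K(\xi)\in\Col(K)$ for $\beta$-almost every $\xi$. In particular $\Col(K)$ has an invariant measure.

\begin{lem}\label{sparse}
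For every finite $R\subset G$ there is a finite symmetric $K'\supset R\cup\{e\}$ such that $\Col(K')$ factors onto an $R$-free subshift $W\subset\{0,1\}^G\setminus\{0^G\}$ in which the cylinder $[1]=\{w:w(e)=1\}$ is $R$-separated.
\end{lem}

\begin{proof}
We may assume that $R$ is symmetric and contains $e$. Take $L\subset G$ of large finite cardinality $\ell$, with $qL\cap L=\emptyset$ for $q\in R\setminus\{e\}$. Put $S=(L^{-1}RL)^2$ and $K'=SRS$. Then $|K'|\le|R|^5\ell^8$.

If $\emptyset\ne P\subset L$ and $Pg=P$, then $g\in L^{-1}L$. Each $g\ne e$ fixes at most $2^{\ell/2}$ subsets of $L$ in this way. Also, a non-empty $P$ has at most $\ell$ right translates inside $L$. For large $\ell$ we have $(2^\ell-1-\ell^22^{\ell/2})/\ell\ge|K'|$. So there are non-empty sets $P_1,\dots,P_{|K'|}\subset L$ such that $P_ig=P_j$ implies $i=j$ and $g=e$.

By Lemma~\ref{greedy} there is an $S$-separated clopen $M\subset\Col(K')$ with $SM=\Col(K')$. For $c\in\Col(K')$ put $M(c)=\{g:gc\in M\}$. This set meets $S$. Let $w(c)$ be the indicator function of the union of the \emph{clusters} $P_{c(g)}g$, $g\in M(c)$. The map $c\mapsto w(c)$ is continuous and equivariant. Let $W$ be its image; clearly $0^G\notin W$. The cylinder $[1]$ is $R$-separated by the choice of $L$ and because $L^{-1}RL\subset S$.

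Since $(L^{-1}L)^2\subset S$, two elements $f,f'$ of the support of $w(c)$ lie in the same cluster if and only if $f'f^{-1}\in LL^{-1}$. Suppose that $q\in R$ fixes $w(c)$. Then right multiplication by $q$ preserves the support, so it permutes the clusters. Take $g\in M(c)\cap S$. We have $P_{c(g)}gq=P_{c(g')}g'$ for some $g'\in M(c)$. Hence $c(g')=c(g)$ and $g'=gq=(gqg^{-1})g$. As $gqg^{-1}\in K'$, this forces $q=e$.
\end{proof}

The next lemma is a version of the Ab\'ert--Weiss theorem \cite{AW} in which one continuous map serves all invariant measures.

\begin{lem}\label{derand}
For every neighbourhood $\mathcal V$ of $\beta$ there is a finite $R\subset G$ such that every $R$-free zero-dimensional system $W$ admits a continuous equivariant map $\xi\colon W\to\alf^G$ with $\xi_*\M_G(W)\subset\mathcal V$.
\end{lem}

\begin{proof}
Choose indicators $\psi_1,\dots,\psi_s$ of cylinders with a common shape $F$, and $\delta>0$, such that $\sum_j(\int\psi_j\,d\nu-\int\psi_j\,d\beta)^2\le\delta$ implies $\nu\in\mathcal V$. Take a finite $D$ with $|D|\ge s/\delta$ such that the sets $Fg$, $g\in D$, are disjoint. Put
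\[
u(x)=\sum_{j=1}^s\Big(\frac1{|D|}\sum_{g\in D}\psi_j(gx)-\int\psi_j\,d\beta\Big)^2.
\]
Then $\int u\,d\beta\le\delta$, and $u$ depends only on the coordinates in $T=FD$. By Jensen's inequality it suffices to find $\xi$ with $\int u\circ\xi\,d\nu\le\int u\,d\beta$ for all $\nu\in\M_G(W)$.

Let $R=TT^{-1}$ and partition $W$ into $R$-separated clopen sets $W_1,\dots,W_J$. We define $b\colon W\to\alf$ on these sets in turn, and put $\xi=\hat b$. Let $u_j(w)$ be the mean of $u$ when each coordinate $g\in T$ with $gw\in W_1\cup\dots\cup W_j$ is fixed to be $b(gw)$ and the remaining ones are independent and uniform. Thus $u_0=\int u\,d\beta$ and $u_J=u\circ\xi$.

For $w\in W_j$, $g\in T$ and $a\in\alf$, let $\Delta_g^a(w)$ be the change in the mean $u_{j-1}(g^{-1}w)$ caused by fixing the coordinate $g$ to be $a$. Then $\sum_a\Delta^a_g(w)=0$. Let $b(w)$ be the first letter $a$ with $\sum_{g\in T}\Delta_g^a(w)\le0$. This choice is continuous in $w$. For each $w\in W$ at most one $g\in T$ has $gw\in W_j$. So by invariance
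\[
\int(u_j-u_{j-1})\,d\nu=\int_{W_j}\sum_{g\in T}\Delta_g^{b(w)}(w)\,d\nu(w)\le0.\qedhere
\]
\end{proof}

\subsection{Existence of Thin Systems}

\begin{lem}\label{step}
Let $K\ni e$ be finite and symmetric, let $F,T,F'\subset G$ be finite, $\gamma\in\Col(K)$ and $\eps>0$. There are a finite symmetric $K'\supset F'\cup\{e\}$, a subshift $W\subset\{0,1\}^G\setminus\{0^G\}$ and continuous equivariant maps
\[
\Col(K')\longrightarrow W\overset{\pi}{\longrightarrow}\Col(K)
\]
such that $\pi(w)|_F=\gamma|_F$ for $w\in[1]$, and the $T$-marginals of any two measures in $\pi_*\M_G(W)$ differ by less than $\eps$ in total variation.
\end{lem}

\begin{proof}
Let $\lambda$ be the law of $\hat\chi_K(x)|_T$ under $\beta$, and let $\delta>0$. Choose a continuous $\chi\colon\alf^G\to\{1,\dots,|K|\}$ with $\beta(\chi\ne\chi_K)<\delta$. Let $\Gamma$ be the clopen set of those $x$ for which $\chi(gx)=\chi(x)$ for some $g\in K\setminus\{e\}$. Under $\beta$ the set $\Gamma$ has measure less than $|K|\delta$, and the law of $\hat\chi(x)|_T$ is at distance less than $|T|\delta$ from $\lambda$. The same is true under all measures in some neighbourhood $\mathcal V$ of $\beta$.

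Take $R$ from Lemma~\ref{derand}. Enlarge it to contain $F'$, $K$, $F^{-1}KF$ and $L^{-1}L$ for some $L$ with $|L|>|KF|/\delta$. Let $K'$ and $W$ be given by Lemma~\ref{sparse}, and $\xi\colon W\to\alf^G$ by Lemma~\ref{derand}. Define
\[
b=\gamma(f)\ \text{ on }f[1]\text{ for }f\in F,\qquad b=\chi\circ\xi\ \text{ outside }KF[1]\cup\xi^{-1}(\Gamma).
\]
As $[1]$ is $F^{-1}KF$-separated, this partial map is well defined and has $K$-separated level sets. Extend it by Lemma~\ref{greedy} and put $\pi=\hat b$. Then $\pi(w)|_F=\gamma|_F$ on $[1]$.

For $\nu\in\M_G(W)$ we have $\nu([1])\le1/|L|$, so $\nu(b\ne\chi\circ\xi)\le(|K|+1)\delta$. Hence the $T$-marginal of $\pi_*\nu$ is within $|T|(|K|+2)\delta$ of $\lambda$. It remains to take $\delta$ small.
\end{proof}

\begin{thm}\label{thin}
Every countably infinite group has a thin system which is modelled by all sofic approximations of the group.
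\end{thm}

\begin{proof}
Let $F_1\subset F_2\subset\dots$ be finite sets which exhaust $G$, and let $K_1=\{e\}$. We construct maps $\pi_n\colon\Col(K_{n+1})\to\Col(K_n)$ inductively. Given $K_n$, choose a finite $T_n$ such that for $c\in\Col(K_n)$ the pattern $c|_{T_n}$ decides the restrictions to $F_n$ of $c$ and of its images in all $\Col(K_j)$, $j<n$. Choose $\gamma\in\Col(K_n)$ and a finite $F$ such that a translate of every pattern from $\Bl_{T_n}(\Col(K_n))$ occurs in $\gamma|_F$. Apply Lemma~\ref{step} with $T=T_n$, $F'=F_n$ and $\eps=1/n$. Let $\pi_n$ be the resulting composition $\Col(K_{n+1})\to W_n\to\Col(K_n)$.

Let $Z_n\subset\prod_j\Col(K_j)$ consist of the sequences with $c_j=\pi_j(c_{j+1})$ for $j<n$, and put $Z=\bigcap_nZ_n$. The system $Z_n$ is conjugate to $\prod_{j\ge n}\Col(K_j)$, so it has an invariant measure. Hence so does $Z$. Since the $K_n$ exhaust $G$, the system $Z$ is free.

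Let $\mathcal P_n$ be the partition of $Z$ according to $c_n|_{T_n}$. Each clopen set is a union of atoms of $\mathcal P_n$ for all large $n$. Invariant measures on $Z$ project to invariant measures on $W_n$, so any two of them differ by less than $1/n$ on such unions. Thus $Z$ has exactly one invariant measure.

Let $B_n\subset Z$ be the preimage of $[1]\subset W_n$. It meets every orbit, because $0^G\notin W_n$. By the choice of $\gamma$, every atom of $\mathcal P_n$ contains a translate of $B_n$. Therefore $Z$ is minimal. The $B_n$-name of a point is its image in $W_n$, so $B_n$ determines all unions of atoms of $\mathcal P_n$. Therefore $Z$ is thin.

Let $\Sigma$ be a sofic approximation and $K=K_j$. On the set of vertices at which $\sigma_i$ is $K$-faithful, join $v$ to $\sigma_i(g)v$ for $g\in K\setminus\{e\}$. This graph has no loops and has degrees less than $|K|$. Colour it properly with $|K|$ colours, and extend the colouring arbitrarily to a labelling $a$ of $V_i$. For any finite $F$ and most $v$, the pattern $a^v|_F$ is a proper partial colouring, so it belongs to $\Bl_F(\Col(K))$. Sending $v$ to a point of $\Col(K)$ nearest to $a^v$, we get asymptotically equivariant maps $V_i\to\Col(K)$ along the whole sequence. Taking products gives such maps into each $Z_n$. A diagonal argument gives asymptotically equivariant maps with values in $Z_{n(i)}$, where $n(i)\to\infty$. Since $Z_n\to Z$ in the Hausdorff metric, we may replace each value by a nearest point of $Z$.
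\end{proof}

\section{The Krieger Theorem for Countable Groups}

\subsection{Prescribing the Entropy}
Both of our versions of the Krieger theorem follow from one statement.

\begin{prop}\label{all}
Let $Z$ be thin and $h\in[0,\log k)$. There is a free strictly ergodic subshift $X\subset\alf^G$ which is an almost one-to-one extension of $Z$ and satisfies $h_\Sigma(X)=h$ for every sofic approximation $\Sigma$ that models $Z$.
\end{prop}

\begin{proof}
Put $t=h/\log k$. Take $Y$ from Proposition~\ref{frame} and $X\subset Y\times\alf^G$ from Theorem~\ref{ext}. By Proposition~\ref{frame}(2), the projection of $X$ to $\alf^G$ is a conjugacy onto its image. The system $X$ is free, being an extension of $Z$. If $\Sigma$ models $Z$, then $h_\Sigma(X)=0+t\log k=h$.

The proof of Theorem~\ref{ext} gives a residual set of points of $Y$ with one preimage in $X$. The map $Y\to Z$ is injective outside a countable union of finite fibres. As $Y$ has no isolated points, some point of $Z$ has exactly one preimage in $X$.
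\end{proof}

\begin{thm}\label{main}
Let $G$ be a countably infinite group, $\alf$ an alphabet with $k\ge2$ letters, and $h\in[0,\log k)$. There is a free, minimal, uniquely ergodic subshift $X\subset\alf^G$ such that $h_\Sigma(X)=h$ for every sofic approximation $\Sigma$ of $G$.
\end{thm}

\begin{proof}
Apply Proposition~\ref{all} to the system from Theorem~\ref{thin}.
\end{proof}

\begin{thm}\label{toeplitz}
Let $G$ be a countably infinite residually finite group, $Z=\varprojlim G/H_n$ a free odometer, and $h\in[0,\log k)$. There is a strictly ergodic Toeplitz subshift $X\subset\alf^G$, an almost one-to-one extension of $Z$, such that $h_\Sigma(X)=h$ for every sofic approximation $\Sigma$ that models $Z$. This applies to the approximation given by the actions on $G/H_n$. If $G$ is amenable, then the topological entropy of $X$ is $h$.
\end{thm}

\begin{proof}
Take $X$ from Proposition~\ref{all}, and let $x\in X$ be the only preimage of some $z\in Z$. Fix $g\in G$. By compactness there is a cylinder $U\ni z$, of some level $n$, such that all points of $X$ over $U$ have the letter $x(g)$ at $g$. The normal core $H$ of $H_n$ has finite index and preserves $U$, so $x$ is constant on $gH$. Thus $x$ is Toeplitz, and its orbit is dense in $X$.

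As $Z$ is free, each $g\ne e$ acts on $G/H_n$ without fixed points for large $n$. So these actions form a sofic approximation. Sending each coset to a point of its cylinder shows that it models $Z$. The last claim follows from (S1).
\end{proof}

\begin{rem}
By (S3), the value $\log k$ cannot be included in either theorem. The condition on $\Sigma$ in Theorem~\ref{toeplitz} cannot be dropped: if $\Sigma$ does not model $Z$, then it models no extension of $Z$, and all extensions have entropy $-\infty$.
\end{rem}

\subsection{The Measure Cannot Be Prescribed}
For amenable groups every ergodic, essentially free action has a strictly ergodic model \cite{We2}. The next result shows that Theorem~\ref{main} has no such strengthening in general. The proof uses the classical passage from almost invariant sets to invariant means, see \cite{Sc}.

\begin{thm}\label{jk}
Let $G$ be a countable non-abelian free group and $\eps>0$. There is an ergodic, essentially free, probability measure preserving action of $G$, with a finite generating partition of Shannon entropy less than $\eps$, which is not isomorphic to any uniquely ergodic system.
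\end{thm}

\begin{proof}
Let $s,t$ be two elements of a free basis, and let $\lambda$ be the Haar measure on the $2$-adic integers $\mathbb Z_2$. For $n\ge1$ put
\[
E_n=\big\{z\in\mathbb Z_2: z\bmod 2^{n+6}\in\{0,1,\dots,2n-1\}\big\},\qquad E=\bigcup_{n\ge1}E_n.
\]
Then $\lambda(E)\le1/16$, and $E$ is invariant under the involution $z\mapsto z+(-1)^z$. Let $s$ act by $z\mapsto z+1$. Let $t$ act as the identity on $E$ and as this involution off $E$. Let the other basis elements act trivially. This action preserves $\lambda$, and it is ergodic because $s$ is.

Let $\mu$ be the product of $\lambda$ with a non-trivial Bernoulli measure on $\{0,1\}^G$. We regard $E_n$ and $E$ as subsets of the product. The diagonal action is ergodic and essentially free. The transformation $s$ of $\mathbb Z_2$ has finite generating partitions of arbitrarily small entropy, for instance by Proposition~\ref{frame} for the group $\mathbb Z$. With a sufficiently biased Bernoulli measure we get the required partition.

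For real $v\in L^2(\mu)$ put $\mathcal Q(v)=\|v+sv\|^2+\|v+tv\|^2$. We claim that
\begin{equation}\label{gap}
\mathcal Q(v)\ge\tfrac12\|v\|^2\quad\text{if $v$ vanishes off }E.
\end{equation}
Write $v=v'+v''$, where $v'$ is the conditional expectation of $v$ on $\mathbb Z_2$. This decomposition is orthogonal and equivariant, so $\mathcal Q(v)=\mathcal Q(v')+\mathcal Q(v'')$. As $v'$ vanishes off $E$, we have $tv'=v'$ and $\mathcal Q(v')\ge4\|v'\|^2$. The vector $v''$ lies in $L^2(\mathbb Z_2)\otimes L^2_0(\{0,1\}^G)$. The second factor is a multiple of the regular representation, and by Fell's absorption principle so is the tensor product. On this space $s+s^{-1}+t+t^{-1}$ has norm $2\sqrt3$ \cite{Ke}. Hence $\mathcal Q(v'')\ge(4-2\sqrt3)\|v''\|^2$, and \eqref{gap} follows.

Suppose that the action is realized on a uniquely ergodic system. We have $\mu(sE_n\triangle E_n)=\mu(E_n)/n$, and the other basis elements preserve $E_n$. So every weak$^*$ limit point of the measures $\mu_n=\mu(\,\cdot\mid E_n)$ is invariant, and therefore $\mu_n\to\mu$.

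The function $(-1)^z$ has norm $1$, and the value of $\mathcal Q$ on it is $4\lambda(E)\le1/4$. By density there is a function $f$, continuous on the model, with $\mathcal Q(f)<\frac12\|f\|^2$. Put $v_n=f\mathbf 1_{E_n}/\sqrt{\mu(E_n)}$. Since $f$ is bounded and the $E_n$ are asymptotically invariant,
\[
\|v_n\|^2=\int f^2\,d\mu_n\to\|f\|^2,\qquad
\mathcal Q(v_n)=\int\big((f+sf)^2+(f+tf)^2\big)\,d\mu_n+o(1)\to\mathcal Q(f).
\]
For large $n$ this contradicts \eqref{gap}.
\end{proof}

\end{document}
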